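\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{mathtools,amssymb,amsthm,fullpage,hyperref}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm d}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\numberwithin{equation}{section}

\title[One force, one solution in every dimension]{The one force--one solution principle for directed polymers in a Poisson environment in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a directed polymer with Gaussian steps on $\R^d$ in an environment of Poisson point sources, or equivalently a kick-forced KPZ or Burgers equation. The strengths of the sources have a polynomial tail whose index can be arbitrarily large. In every dimension, at every positive temperature and for every slope, we prove that ratios of partition functions converge almost surely, that the limit attracts all initial data of that slope, and that it is the only stationary solution of that slope. This confirms a conjecture of Bakhtin and Khanin for this model. On the whole space such a statement was known only in dimension one or in weak disorder. For environments with lighter tails, we show that the same conclusion follows from any polynomial lower bound on the fluctuations of the free energy.
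\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}\label{sec:motivation}

As a function of its starting point, the partition function of a directed polymer solves a heat equation with multiplicative noise. Its logarithm solves an equation of KPZ type. One of the first questions about this random field is whether it has a limit when the length of the polymer goes to infinity.

\smallskip In \emph{weak disorder}, which requires $d\geq3$, the answer comes from a martingale: the normalized partition function $W_n^x$ started from $x$ converges to a positive limit \cite{CY06}. Much more is known there. Junk \cite{J22} determined the speed at which the field $(W_n^x)_x$ homogenizes beyond the $L^2$-phase, and a local limit theorem is now available in the whole phase \cite{JL26}.

\smallskip In \emph{strong disorder} the martingale tends to zero, and only the ratios $W_n^x/W_n^0$ can have a non-trivial limit. Their convergence is what one needs to define the polymer measure in infinite volume. For the KPZ and Burgers equations, the corresponding statement is the \emph{one force--one solution principle}: for each average slope, the forcing determines a unique stationary solution, and this solution attracts the other ones. Bakhtin and Khanin \cite{BK18} conjectured that the principle holds in all dimensions. On the whole space and in strong disorder, the proofs we know of are for $d=1$, where paths are ordered and cannot pass each other without meeting.

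\smallskip In this paper we prove the principle in every dimension for a polymer in a Poisson environment. We replace the ordering of paths by the following mechanism. With positive probability the environment contains a corridor so favorable that all polymers want to use it, and two disjoint corridors of that quality are much less likely than one.

\subsection{Definition of the model}\label{sec:def}

Fix $d\geq1$, an inverse temperature $\beta>0$, an intensity $\rho>0$ and a probability measure $\nu$ on $\R$. Throughout the paper we assume that
\begin{align}\label{eq:M}\tag{M}
\int(\omega^+)^{100d}\,\nu(\dd\omega)<\infty.
\end{align}
The \emph{environment} $(\Pi_k)_{k\in\Z}$ consists of independent Poisson processes on $\R^d\times\R$ with intensity $\rho\,\dd z\,\nu(\dd\omega)$. At time $k-\frac12$, the polymer is weighted by the measure
\begin{align*}
M_k\coloneqq\operatorname{Leb}+\sum_{(z,\omega)\in\Pi_k}e^{\beta\omega}\delta_z.
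\end{align*}
Let $p_t(x)\coloneqq(2\pi t)^{-d/2}e^{-|x|^2/2t}$. For integers $s<t$ and $x,y\in\R^d$, the \emph{partition function} is
\begin{align}\label{eq:Z}
Z_{s,t}(x,y)\coloneqq\int p_{1/2}(z_{s+1}-x)\prod_{k=s+2}^tp_1(z_k-z_{k-1})\;p_{1/2}(y-z_t)\prod_{k=s+1}^tM_k(\dd z_k).
\end{align}
We call $(z_{s+1},\dots,z_t)$ a \emph{path}. The kernels compose, $Z_{s,u}(x,z)=\int Z_{s,t}(x,y)Z_{t,u}(y,z)\dd y$. Integrating out the $z_k$ gives
\begin{align}\label{eq:FK}
Z_{s,t}(x,y)=p_{t-s}(y-x)\,E^{x,y}_{s,t}\Big[e^{\sum_{k=s+1}^tV_k((X_{k-1}+X_k)/2)}\Big],
\end{align}
where $X$ is a Brownian bridge from $(s,x)$ to $(t,y)$ and
\begin{align*}
V_k(x)\coloneqq\log\Big(1+\sum_{(z,\omega)\in\Pi_k}e^{\beta\omega}p_{1/4}(z-x)\Big)\geq0.
\end{align*}
The model is thus a Gaussian random walk in a smooth stationary potential. It combines the kick forcing of \cite{BL19} with point sources as in \cite{BCK14,BeL22}. Other diffusion constants are covered by rescaling space.

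\smallskip A \emph{global solution} is a family $(u_t)_{t\in\Z}$ of functions $\R^d\to(0,\infty)$ such that
\begin{align}\label{eq:solution}
u_s(x)=\int Z_{s,t}(x,y)u_t(y)\dd y\qquad\text{for all }s<t\text{ and }x\in\R^d.
\end{align}
After reversing time, which preserves the law of the environment, \eqref{eq:solution} is the heat equation with multiplicative kicks $M_k$. Between kicks, $\log u$ solves the unforced KPZ equation and $-\nabla\log u$ solves the viscous Burgers equation. We say that a function $\varphi$ has \emph{slope} $v\in\R^d$ if $\log\varphi(x)=v\cdot x+o(|x|)$ as $|x|\to\infty$.

\smallskip The free energy is $F\coloneqq\lim_n\frac1n\E[\log Z_{0,n}(0,0)]$, and we write
\begin{align*}
L_{s,t}(x,y)\coloneqq\log Z_{s,t}(x,y)-(t-s)F,\qquad\Delta_{s,t}(x,y)\coloneqq L_{s,t}(x,y)+\frac{|y-x|^2}{2(t-s)}.
\end{align*}
The next theorem collects estimates of a standard type. We prove it in the appendix.

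\begin{thmx}\label{thmx:crude}
The limit $F$ exists and is finite, and the following hold.
\begin{itemize}
\item[(i)] For all $n$, $\E[L_{0,n}(0,0)]\leq0$ and $\E|L_{0,n}(0,0)|+\E[\sup_yL_{0,n}(0,y)^+]\leq Cn^{4/5}$.
\item[(ii)] Almost surely, $\sup_{x,y}\Delta_{s,t}(x,y)/(1+|x|+|y|)<\infty$ for all $s<t$.
\item[(iii)] Almost surely, $\displaystyle\lim_{n\to\infty}\max_{|s|\leq n/2}\sup_{x,y}\frac{|\Delta_{s,n}(x,y)|}{n+|x|+|y|}=0$.
\end{itemize}
\end{thmx}

We say that the model has \emph{polynomial fluctuations} if
\begin{align}\label{eq:P}\tag{P}
\limsup_{n\to\infty}\frac{\log\E\big|\log Z_{0,n}(0,0)-nF\big|}{\log n}>0.
\end{align}
This is a weak form of the statement that the fluctuation exponent is positive. It can be verified for a large class of environments.

\begin{proposition}\label{prop:P}
If $\int(\omega^+)^b\nu(\dd\omega)=\infty$ for some $b<\infty$, then \eqref{eq:P} holds.
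\end{proposition}

For example, \eqref{eq:M} and \eqref{eq:P} both hold, for all $\beta$ and $\rho$, if $\nu((u,\infty))\sim u^{-a}$ with any $a>100d$.

\subsection{Main result and related literature}\label{sec:result}

\begin{theorem}\label{thm:main}
Let $d\geq1$ and assume \eqref{eq:M} and \eqref{eq:P}. For every $v\in\R^d$ there is a global solution $B^v$ with $B_0^v(0)=1$, which is a measurable function of the environment, such that almost surely every $B_t^v$ has slope $v$ and the following hold.
\begin{itemize}
\item[(i)] \textbf{Convergence}: Almost surely, for every $s\in\Z$ and every sequence with $z_n/n\to v$,
\begin{align*}
\lim_{n\to\infty}\frac{Z_{s,n}(x,z_n)}{Z_{0,n}(0,z_n)}=B_s^v(x)\qquad\text{locally uniformly in }x.
\end{align*}
\item[(ii)] \textbf{Attraction}: Almost surely, for every $s\in\Z$ and every sequence of positive measurable functions with $\sup_y|\log\varphi_n(y)-v\cdot y|/(n+|y|)\to0$,
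\begin{align*}
\lim_{n\to\infty}\frac{\int Z_{s,n}(x,y)\varphi_n(y)\dd y}{\int Z_{0,n}(0,y)\varphi_n(y)\dd y}=B_s^v(x)\qquad\text{locally uniformly in }x.
\end{align*}
\item[(iii)] \textbf{Uniqueness}: Let $u$ be a random global solution, defined on any extension of the probability space. If the law of $u_t/u_t(0)$ does not depend on $t$ and $u_0$ has slope $v$ almost surely, then $u=u_0(0)B^v$ almost surely.
\end{itemize}
\end{theorem}

By (i), the increments of $\log B^v$ are stationary in space and time, and $B_t^v/B_t^v(0)$ depends only on $(\Pi_k)_{k>t}$. In the language of first-passage percolation, $\log B^v$ is the Busemann function in direction $v$.

\smallskip Let $\mathbb H_v$ be the set of continuous positive functions $\varphi$ of slope $v$ with $\varphi(0)=1$. The \emph{polymer measure} $\mu_n^\varphi$ is the law on $(\R^d)^n$ with density proportional to $\prod_{k=1}^nZ_{k-1,k}(x_{k-1},x_k)\,\varphi(x_n)$, where $x_0=0$. The polymer with a free endpoint corresponds to $\varphi\equiv1$.

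\begin{corollary}\label{cor:measure}
Assume \eqref{eq:M} and \eqref{eq:P}, and let $v\in\R^d$.
\begin{itemize}
\item[(i)] Almost surely, for all $k\in\N$ and $\varphi\in\mathbb H_v$, the law of the first $k$ steps under $\mu_n^\varphi$ converges in total variation as $n\to\infty$, to a limit that does not depend on $\varphi$.
\item[(ii)] Consider the Markov chain on $\mathbb H_v$ that applies an independent copy of $Z_{0,1}$ and then normalizes at the origin. It has exactly one invariant probability measure, and it converges to that measure in law from every starting point.
\end{itemize}
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:main}(ii), the density of the first $k$ steps converges pointwise to the probability density $\prod_{j\leq k}Z_{j-1,j}(x_{j-1},x_j)B_k^v(x_k)$. Part (i) follows from Scheff\'e's lemma. The law of $B_0^v$ is invariant by \eqref{eq:solution}, and Theorem~\ref{thm:main}(ii) with $s=0$ gives convergence to it from each $\varphi\in\mathbb H_v$.
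\end{proof}

The one force--one solution principle has been established in three situations.

\smallskip The first is a compact space. The theory starts with Sinai \cite{S91} and with E, Khanin, Mazel and Sinai \cite{EKMS00}, and it covers tori of any dimension \cite{GIKP05}.

\smallskip The second is weak disorder, where the stationary solution is the martingale limit. See Kifer \cite{K97} and the references in Section~\ref{sec:motivation}.

\smallskip The third is the real line. Bakhtin, Cator and Khanin \cite{BCK14} treated the inviscid equation with Poisson forcing. Bakhtin and Li \cite{BL19} treated the viscous equation with kick forcing, and their theorem is the closest to ours. See also \cite{DGR21,JRS22} for forcing that is white in time and \cite{JR20} for lattice polymers. These works use either the planar coalescence argument of Licea and Newman \cite{LN96} or comparison principles that are special to $d=1$.

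\smallskip For $d\geq2$ in strong disorder, stationary solutions have been constructed by compactness \cite{D20,GJR23}. That method does not show that they are unique, that they are determined by the forcing, or that they attract anything. Coalescence of geodesics in higher dimensions is studied in \cite{A23} under unproven hypotheses. To our knowledge, Theorem~\ref{thm:main} together with Proposition~\ref{prop:P} is the first unconditional proof of the principle for a translation invariant forcing on $\R^d$, $d\geq2$, outside of weak disorder.

\smallskip The polynomial tail enters only through Proposition~\ref{prop:P}. We do not make the polymers meet at a single large source. If the tail index is $a$, then the largest source within distance $n$ of the origin in space-time has strength $n^{(d+1)/a+o(1)}$. Such sources are predicted to be irrelevant once this is below the KPZ fluctuation scale, see \cite{BBP07} for $d=1$, and our result holds for arbitrarily large $a$.

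\subsection{Strategy}\label{sec:strategy}

The size of the fluctuations is unknown, so we measure everything in terms of
\begin{align*}
g(n)\coloneqq1+\E\big[L_{0,n}(0,0)^-\big].
\end{align*}
By Theorem~\ref{thmx:crude}(i), $\E|L_{0,n}(0,0)|\leq2g(n)\leq Cn^{4/5}$. Under \eqref{eq:P} we can therefore fix $\kappa\in(0,\frac15)$ with $\limsup_ng(n)n^{-\kappa}=\infty$. Let $\gamma(t)\coloneqq\max(t^\kappa,t^{1-\kappa})$. We call a pair $(T,\sigma)\in\N\times(0,\infty)$ a \emph{frame} if
\begin{align}\label{eq:frame}
g(n)\leq\sigma\gamma(n/T)\qquad\text{for all }n\in\N,
\end{align}
and we call the frame \emph{regular} if $\sigma=g(T)$. In a frame, the unit of time is $T$, the unit of free energy is $\sigma$ and the unit of length is $w\coloneqq\sqrt{T\sigma}$. Accordingly we set, for $s<t$ in $T^{-1}\Z$,
\begin{align*}
\ell_{s,t}(x,y)\coloneqq\sigma^{-1}L_{sT,tT}(wx,wy),\qquad D_{s,t}(x,y)\coloneqq\ell_{s,t}(x,y)+\frac{|y-x|^2}{2(t-s)}.
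\end{align*}

The proof has two parts. The first says that, seen from a frame, the distant future acts as a terminal condition whose logarithm grows at most linearly.

\begin{theorem}\label{thm:envelope}
For every $\delta>0$ there exists $\Lambda\geq1$ with the following property. In every frame with $T$ large enough there is an event of probability at least $1-\delta$, determined by $(\Pi_k)_{k\geq1}$, on which for all large $n\in T^{-1}\N$ and all $|z|\leq n$,
\begin{align}
\ell_{0,n}(y,z)-\ell_{0,n}(0,z)&\leq\Lambda(1+|y|)&&\text{for all }y\in\R^d,\label{eq:env_up}\\
\ell_{0,n}(y,z)-\ell_{0,n}(0,z)&\geq-\Lambda(1+|y|)&&\text{for all }|y|\leq n/4.\label{eq:env_low}
\end{align}
\end{theorem}

This is a version of Newman's straightness estimate \cite{N95}. The point is that $\Lambda$ does not depend on the frame. We could not afford even a logarithmic loss.

\smallskip The second part says that, with a probability that does not depend on the frame, the polymer forgets all such terminal conditions at once. Let $\Psi_\Lambda$ be the set of measurable functions with $|\psi(y)|\leq\Lambda(1+|y|)$. Given a frame and a time $\tau\in T^{-1}\N$, let
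\begin{align*}
Z^\psi(x)\coloneqq\int e^{L_{0,\tau T}(x,y)+\sigma\psi(y/w)}\dd y.
\end{align*}

\begin{theorem}\label{thm:bottleneck}
Assume \eqref{eq:P} and let $\Lambda\geq1$. There exist $c_0>0$ and a sequence of frames with $T\to\infty$, each with a time $\tau\in(0,1]$, such that the following holds for every $x\in\R^d$. There are events $\mathcal E_x$, determined by $\Pi_1,\dots,\Pi_{\tau T}$, with $\liminf\P(\mathcal E_x)\geq c_0$ along the sequence, on which
\begin{align}\label{eq:cross}
\Big|\log\frac{Z^\psi(x)}{Z^\psi(0)}-\log\frac{Z^{\psi'}(x)}{Z^{\psi'}(0)}\Big|\leq2e^{-\sigma}\qquad\text{for all }\psi,\psi'\in\Psi_\Lambda.
\end{align}
\end{theorem}

Two paths that visit the same source can exchange their futures. The left-hand side of \eqref{eq:cross} is therefore controlled by the probability that two polymers, started from $0$ and $x$, are disjoint. Let $\pi(u)$ be the probability that $\ell_{0,\tau}(0,y)\geq u$ for some $y$. On this event, both polymers reach a free energy of almost $u$, whatever their terminal conditions. By an inequality of van den Berg--Kesten type (Lemma~\ref{lem:BK}), they do so disjointly with probability at most $C\pi(\vartheta u)^2$, where $\vartheta$ is close to one. It thus suffices to find a level $u$ with $\pi(u)\gg\pi(\vartheta u)^2$ and with $\pi(u)$ bounded from below.

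\smallskip This requires a lower bound on the upper tail at scale $\sigma$, and here we use regular frames. If the polymer could never beat the limiting free energy in such a frame, then a long polymer would have to be almost straight and almost free of losses. There are too few straight lines for that (Lemma~\ref{lem:gain}).

\smallskip Together, the two theorems show that the ratio in Theorem~\ref{thm:main}(i) converges at a given $x$ with positive probability. Analyticity in $x$ and ergodicity then finish the proof.

\smallskip Several ingredients have precedents. Working at scales where the fluctuations obey power-law bounds relative to other scales is familiar from rotationally invariant first-passage percolation \cite{BSS23}, where unboundedness of the tails is also proved in the plane. The van den Berg--Kesten inequality \cite{BK85} is a standard tool for bounding the number of disjoint geodesics, see for example \cite{BHS22}. Its extension to positive temperature is delicate, see \cite{GHZ25}. The version we need follows by combining the original splitting proof with the well-known representation of a Gibbs measure by a Poisson process.

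\subsection{Limitations and extensions}\label{sec:limitations}

We do not prove \eqref{eq:P} when $\omega^+$ has moments of all orders, so in that case Theorem~\ref{thm:main} is conditional. One does not expect \eqref{eq:P} in weak disorder. In strong disorder it amounts to the positivity of the KPZ exponent.

\smallskip Two features of the model are used in an essential way. The Gaussian steps and the Poisson sources make it exactly invariant under shears, so that its shape function is a parabola. The point masses allow two paths to meet exactly. Our proof does not cover the simple random walk model of \cite{J22}, which lacks the first feature. Nor does it cover general smooth potentials, which lack the second.

\smallskip The exceptional null set in Theorem~\ref{thm:main} depends on $v$. This is to be expected, since exceptional slopes appear already in $d=1$, see \cite{JRS22}. We obtain no rate of convergence, because \eqref{eq:P} does not say how often regular frames occur. The exponent in \eqref{eq:M} has not been optimized.

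\subsection{Outline and conventions}

Section~\ref{sec:frames} contains estimates that hold uniformly over frames. Theorem~\ref{thm:envelope} is proved in Section~\ref{sec:envelope} and Theorem~\ref{thm:bottleneck} in Section~\ref{sec:bottleneck}. In Section~\ref{sec:main} we deduce Theorem~\ref{thm:main} and prove Proposition~\ref{prop:P}. The appendix contains the proof of Theorem~\ref{thmx:crude}.

\smallskip Constants $c,C$ may change from line to line. They may depend on the model and on $\kappa$, but never on the frame. Taking $n=1$ in \eqref{eq:frame} gives $\sigma\geq T^\kappa$. We write $o(1)$ for terms that vanish as $T\to\infty$, uniformly over frames; an example is $\sigma^{-1}\log T$. A fixed rescaled time, such as $\eta$ or $\theta$ below, is understood to be rounded down to $T^{-1}\Z$. Maximizers are chosen measurably, and $e_1,\dots,e_d$ are the coordinate vectors.

\section{Estimates in a frame}\label{sec:frames}

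\subsection{Symmetries and superadditivity}

\begin{lemma}\label{lem:basic}
\begin{itemize}
\item[(i)] The law of the family $(\Delta_{s,t}(x,y))_{s,t,x,y}$ is unchanged if $\Delta_{s,t}(x,y)$ is replaced by $\Delta_{s+1,t+1}(x,y)$, by $\Delta_{-t,-s}(y,x)$, or by $\Delta_{s,t}(x+a+sv,y+a+tv)$ with $a,v\in\R^d$.
\item[(ii)] The function $L_{s,t}(x,y)+|x|^2+|y|^2$ is convex in $(x,y)$. If $\varphi>0$ and $u(x)=\int Z_{s,t}(x,y)\varphi(y)\dd y$ is finite for all $x$, then $u$ is real analytic and $\log u(x)+|x|^2$ is convex.
\item[(iii)] For $s<t<r$ and all $x,y,z$, we have $L_{s,r}(x,z)\geq L_{s,t}(x,y)+L_{t,r}(y,z)$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from \eqref{eq:FK}, because the $V_k$ are independent, identically distributed and stationary. Since $p_{1/2}(x)=\pi^{-d/2}e^{-|x|^2}$, formula \eqref{eq:Z} shows that $e^{|x|^2+|y|^2}Z_{s,t}(x,y)$ and $e^{|x|^2}u(x)$ are Laplace transforms of positive measures. This gives (ii).

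For (iii), let $f(y)=Z_{s,t}(x,y)Z_{t,r}(y,z)$. By (ii) there is a vector $\xi$ with $f(y+h)\geq f(y)e^{\xi\cdot h-2|h|^2}$ for all $h$. Hence $\int f\geq(\pi/2)^{d/2}f(y)\geq f(y)$.
\end{proof}

We refer to the last symmetry in (i) as \emph{shear invariance}. Let $\mathsf H_0\coloneqq0$ and $\mathsf H_n\coloneqq\sup_yL_{0,n}(0,y)$. The supremum is attained by Theorem~\ref{thmx:crude}(ii). Restarting from the maximizer and using Lemma~\ref{lem:basic}(iii), we get
\begin{align}\label{eq:restart}
\mathsf H_{n+m}\geq\mathsf H_n+\mathsf H_m',
\end{align}
where $\mathsf H'_m$ has the law of $\mathsf H_m$ and is independent of $(\Pi_k)_{k\leq n}$.

\begin{lemma}\label{lem:max}
Let $G(n)\coloneqq\max_{k\leq n}g(k)$. Then $\E[\mathsf H_n^+]\leq\E[\mathsf H_n^-]\leq g(n)$, and for $u>0$,
\begin{align*}
\P\big(\max\nolimits_{k\leq n}\mathsf H_k\geq u\big)\leq4G(n)/u.
\end{align*}
\end{lemma}

\begin{proof}
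By \eqref{eq:restart} and Theorem~\ref{thmx:crude}(i), $j\E[\mathsf H_n]\leq C(jn)^{4/5}$ for all $j$, so $\E[\mathsf H_n]\leq0$. Since $\mathsf H_n\geq L_{0,n}(0,0)$, the first claim follows.

For the second we may assume $u\geq4G(n)$. Apply \eqref{eq:restart} at the first $k$ with $\mathsf H_k\geq u$, and note that $\P(\mathsf H_{n-k}\geq-2G(n))\geq\frac12$. The probability in question is thus at most $2\P(\mathsf H_n\geq u-2G(n))\leq4G(n)/u$.
\end{proof}

\begin{lemma}\label{lem:regular}
If $(T,\sigma)$ is a frame and $T'\in\N$, then $(T',\sigma\gamma(T'/T))$ is a frame. Under \eqref{eq:P}, there are regular frames with arbitrarily large $T$.
\end{lemma}

\begin{proof}
The first claim holds because $\gamma(st)\leq\gamma(s)\gamma(t)$. By the choice of $\kappa$, there are arbitrarily large $T_1$ with $g(n)\leq g(T_1)(n/T_1)^\kappa$ for all $n\leq T_1$. Since $g(n)\leq Cn^{4/5}$, the ratio $g(n)/n^{1-\kappa}$ attains its maximum over $n\geq T_1$ at some $T$. Then \eqref{eq:frame} holds with $\sigma=g(T)$ for $n\geq T_1$. In particular $g(T_1)\leq g(T)(T_1/T)^\kappa$, which gives \eqref{eq:frame} for $n\leq T_1$.
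\end{proof}

We now fix a frame and record these facts in rescaled form. If $x$ and $y$ are random points that are independent of the environment between times $s$ and $t$, then shear invariance and \eqref{eq:frame} give
\begin{align}\label{eq:connect}
\E\big[D_{s,t}(x,y)^-\,\big|\,x,y\big]\leq\gamma(t-s).
\end{align}
For $v\in\R^d$, let
\begin{align*}
H_t^v\coloneqq\sup_y\big\{\ell_{0,t}(0,y)+v\cdot y\big\}-\tfrac12|v|^2t,\qquad H_t\coloneqq H_t^0=\sigma^{-1}\mathsf H_{tT}.
\end{align*}
By shear invariance, the law of the process $H^v$ does not depend on $v$. Hence
\begin{align}\label{eq:max}
\P(H_t^v\geq u)\leq\gamma(t)/u,\qquad\P\big(\max\nolimits_{s\leq t}H_s^v\geq u\big)\leq4\gamma(t)/u.
\end{align}
The tilts are used to confine the polymer, through the bound
\begin{align}\label{eq:tilt}
\ell_{0,t}(0,y)\leq\max_{\pm,i}H_t^{\pm\lambda e_i}+\tfrac12\lambda^2t-\lambda|y|_\infty\qquad(\lambda\geq0).
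\end{align}
Finally, since $\int e^{-\sigma|y|_\infty/w}\dd y\leq CT^{d/2}$, every measurable $f$ satisfies
\begin{align}\label{eq:laplace}
\sigma^{-1}\log\int e^{\sigma f(y/w)}\dd y\leq\sup_y\big\{f(y)+|y|_\infty\big\}+o(1).
\end{align}

\subsection{Lower tails}

Condition \eqref{eq:frame} bounds only a first moment. We improve it by giving the polymer several independent routes. Let $\ell_t^K$ be defined like $\ell_{0,t}(0,0)$, but with the integral \eqref{eq:Z} restricted to paths that satisfy $|z_k|_\infty\leq Kw$ for all $k$. It depends only on the sources in this tube.

\begin{lemma}\label{lem:tube}
In every frame with $T$ large enough, $\P(\ell_t^K\leq-K^2/5)\leq CK^{-2}$ for all $t\leq1$ and $K\geq20$.
\end{lemma}

\begin{proof}
Let $u=K^2/20$. By \eqref{eq:connect}, \eqref{eq:max} and time reversal, the following hold outside an event of probability $CK^{-2}$:
\begin{align*}
\ell_{0,t}(0,0)\geq-2u,\qquad\max_{s\leq t}\max_{\pm,i}H_s^{\pm Ke_i}\leq u,\qquad\max_{0<s<t}\sup_y\ell_{s,t}(y,0)\leq u.
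\end{align*}
Let $A$ be one of the $2d$ half-spaces $\{\pm z\cdot e_i>Kw\}$, and consider the contribution to $e^{\sigma\ell_{0,t}(0,0)}$ of the paths with $z_k\in A$. By the third bound, the part of the integral after $z_k$ is at most $e^{\sigma u}$. The part up to and including $z_k$ has mass at most $2\int_Ae^{L_{0,k}(0,y)}\dd y$, because a Gaussian step from a point of $A$ ends in $A$ with probability at least $\frac12$.

We sum over $k$ and $A$, and use \eqref{eq:tilt} with $\lambda=K$ and \eqref{eq:laplace}. The paths that leave the tube contribute at most
\begin{align*}
\exp\big(\sigma(2u-K^2/2+K+o(1))\big)\leq e^{-\sigma K^2/3}.
\end{align*}
The total is at least $e^{-\sigma K^2/10}$, so the remaining paths contribute more than $e^{-\sigma K^2/5}$.
\end{proof}

\begin{lemma}\label{lem:moments}
For every $r\in\N$ there exists $C_r$ such that $\|\ell_{0,t}(0,0)^-\|_r\leq C_r\gamma(t)$ for all frames and all $t$.
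\end{lemma}

\begin{proof}
By Lemma~\ref{lem:regular} it suffices to treat $t=1$. Let $Q(T_0)$ be the supremum of $\E[(\ell_{0,1}(0,0)^-)^r]$ over frames with $T\leq T_0$. It is finite, since $L_{0,T}(0,0)\geq-CT$ by \eqref{eq:FK} and $\sigma\geq1$.

Let $m=r+1$ and $\eta\in(0,\frac14)$. Given $u$, put $K^2=\eta u/(20m^2)$ and $x_i=3iKe_1$ for $i=1,\dots,m$. By Lemma~\ref{lem:basic}(iii),
\begin{align*}
\ell_{0,1}(0,0)\geq D_{0,\eta}(0,x_i)+\ell_{\eta,1-\eta}(x_i,x_i)+D_{1-\eta,1}(x_i,0)-9m^2K^2/\eta.
\end{align*}
The tubes of radius $K$ around the $x_i$ are disjoint, so the middle terms are bounded from below by independent copies of $\ell_{1-2\eta}^K$. Moreover $9m^2K^2/\eta+K^2/5\leq u/2$. Thus, if $K\geq20$ and $T$ is large,
\begin{align*}
\P\big(\ell_{0,1}(0,0)\leq-u\big)\leq(CK^{-2})^m+2m\,\P\big(\ell_{0,\eta}(0,0)\leq-u/4\big).
\end{align*}
We integrate against $ru^{r-1}\dd u$ and bound the last term using the frame $(\eta T,\sigma\eta^\kappa)$. This gives
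\begin{align*}
\E\big[(\ell_{0,1}(0,0)^-)^r\big]\leq C(r,\eta)+2m4^r\eta^{\kappa r}Q(T)
\end{align*}
for $T\geq T_*(\eta)$. Choose $\eta$ with $2m4^r\eta^{\kappa r}\leq\frac12$. Then $Q(T_0)\leq\max(Q(T_*),2C(r,\eta))$ for all $T_0$.
\end{proof}

\subsection{A bound that is uniform in the endpoints}

\begin{lemma}\label{lem:uniform}
In every frame with $T\geq4$, for all $\delta\in(0,1]$ and $K\geq1$,
\begin{align*}
\P\big(\exists x,y\colon|D_{0,1}(x,y)|>\delta(K^2+|x|^2+|y|^2)\big)\leq C\delta^{-d-1}K^{-2}.
\end{align*}
\end{lemma}

\begin{proof}
We first show that there is a constant $C_1$ such that, for all $R>0$,
\begin{align}\label{eq:box}
\P\Big(\sup_{|x|,|y|\leq R}|D_{0,1}(x,y)|>C_1R^2\Big)\leq CR^{-2}.
\end{align}
Since $|D_{0,1}-\ell_{0,1}|\leq2R^2$ on this set, we may replace $D$ by $\ell$.

Let $(x^*,y^*)$ maximize $\ell_{0,1}$ over the set. Then
\begin{align*}
\ell_{0,1}(x^*,y^*)\leq\ell_{-1,2}(0,0)^++D_{-1,0}(0,x^*)^-+D_{1,2}(y^*,0)^-+R^2.
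\end{align*}
The three random terms have bounded expectations, by Lemma~\ref{lem:max} and \eqref{eq:connect}. This gives the upper bound in \eqref{eq:box}.

For the lower bound we use chaining. Let $s_i=2^i/T$ for $0\leq i\leq I$, where $I$ is the last index with $s_I\leq\frac14$. Choose an $Rs_i$-net of the ball $\{|x|\leq R\}$ with at most $Cs_i^{-d}$ points, and let $x_i$ and $y_i$ be the points of this net closest to $x$ and $y$. Apply Lemma~\ref{lem:basic}(iii) along
\begin{align*}
(0,x),(s_0,x_0),\dots,(s_I,x_I),(1-s_I,y_I),\dots,(1-s_0,y_0),(1,y).
\end{align*}
The quadratic terms add up to at most $CR^2$. The first and last pieces are single steps, for which $D\geq-C$ by \eqref{eq:FK}. The middle piece has boundedly many possible endpoints. Each piece between levels $i$ and $i+1$ has at most $Cs_i^{-2d}$ possible pairs of endpoints. By Lemma~\ref{lem:moments} with $r\geq4d/\kappa$, the expected maximum of $D^-$ over these pairs is at most $Cs_i^{\kappa/2}$. Summing over $i$ gives $\inf\ell_{0,1}\geq-CR^2-Y$ with $Y\geq0$ and $\E[Y]\leq C$. This proves \eqref{eq:box}.

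Now let $K_i=2^iK$ for $i\geq0$, and define $R_i$ by $C_1R_i^2=\delta K_i^2/4$. The set $\{|x|,|y|\leq K_i\}$ is covered by $C\delta^{-d}$ products of two balls of radius $R_i$. By shear invariance, \eqref{eq:box} applies to each of them. Hence $|D_{0,1}|\leq\delta K_i^2/4$ on this set, except with probability $C\delta^{-d-1}K_i^{-2}$. The lemma follows by summing over $i$.
\end{proof}

\section{Proof of Theorem~\ref{thm:envelope}: Straightness}\label{sec:envelope}

Let $t_j=2^j$ and $\delta_j=2^{-j\kappa/(2d+2)}$. We apply Lemma~\ref{lem:uniform} in the frame $(2^jT,2^{j(1-\kappa)}\sigma)$ with $\delta=\delta_j$ and $K=2^{j\kappa/2}$. In the units of the original frame, it says that outside an event of probability $C2^{-j\kappa/2}$,
\begin{align}\label{eq:dyadic}
\max\big\{|D_{0,t_j}(x,y)|,|D_{t_j,t_{j+1}}(x,y)|\big\}\leq\delta_j\Big(t_j+\frac{|x|^2+|y|^2}{t_j}\Big)\qquad\text{for all }x,y.
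\end{align}
We can therefore choose $j_0$, independent of the frame, such that \eqref{eq:dyadic} holds for all $j\geq j_0$ with probability at least $1-\delta$. We may also assume that $\delta_{j_0}$ is smaller than any given numerical constant. By Theorem~\ref{thmx:crude}(iii), almost surely for all large $n$,
\begin{align}\label{eq:shape}
|D_{s,n}(x,y)|\leq n+|x|+|y|\qquad\text{for all }0\leq s\leq n/2\text{ and all }x,y.
\end{align}
We show that \eqref{eq:dyadic} and \eqref{eq:shape} imply the theorem.

\smallskip Let $n$ be large and $|z|\leq n$. If $|y|>n/4$, then \eqref{eq:env_up} follows directly from \eqref{eq:shape}. So let $|y|\leq n/4$. Define $J$ by $t_J\leq n/2<t_{J+1}$, and let $i$ be the smallest index with $i\geq j_0$ and $t_i\geq|y|$. Then $i\leq J$.

Let $y'\in\{0,y\}$, let $\mu$ be the polymer measure from $(0,y')$ to $(n,z)$, and let $X_j$ be its rescaled position at time $t_j$. We claim that
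\begin{align}\label{eq:straight}
\mu(|X_i|\leq Ct_i)\geq\tfrac12.
\end{align}

The density of $wX_J$ at $wx$ is $e^{\sigma f(x)}$, where
\begin{align*}
f(x)=\ell_{0,t_J}(y',x)+\ell_{t_J,n}(x,z)-\ell_{0,n}(y',z)\leq-\frac{|x|^2}{8t_J}+Ct_J.
\end{align*}
Here we used \eqref{eq:dyadic}, \eqref{eq:shape}, $|y'|\leq t_J$ and $n\leq4t_J$. Hence there is a constant $A_J\geq1$, independent of $n$, $y$, $z$ and the frame, such that $\mu(|X_J|>A_Jt_J)\leq\frac14$.

Next let $i\leq j<J$, and condition on $X_{j+1}=x'$, where $|x'|\leq At_{j+1}$ and $A\geq1$. Put $m=(y'+x')/2$, so that $|m|\leq At_j+t_i\leq2At_j$. The conditional density of $wX_j$ at $wx$ is $e^{\sigma f(x)}$, where now
\begin{align*}
f(x)&=-\frac{|x-m|^2}{t_j}+D_{0,t_j}(y',x)+D_{t_j,t_{j+1}}(x,x')-D_{0,t_{j+1}}(y',x')\\
&\leq-\frac{|x-m|^2}{2t_j}+C\delta_jA^2t_j.
\end{align*}
The inequality follows from \eqref{eq:dyadic} and $|x|^2\leq2|x-m|^2+2|m|^2$. For a suitable constant $C'$, the conditional probability that $|X_j-m|>C'\delta_j^{1/2}At_j$ is therefore at most
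\begin{align*}
(4\pi t_jT)^{d/2}e^{-\sigma\delta_jt_j}\leq2^{-j-3}.
\end{align*}
The last bound holds for large $T$, because $\sigma\geq T^\kappa$ and $\delta_jt_j\geq2^{j/2}$.

Define $A_j\coloneqq A_{j+1}(1+C'\delta_j^{1/2}+t_i/t_j)$. We have shown that $|X_j|\leq A_jt_j$ for all $i\leq j\leq J$ with $\mu$-probability at least $\frac12$. Since $\sum_j\delta_j^{1/2}<\infty$ and $\sum_{j\geq i}t_i/t_j\leq2$, we have $A_i\leq C$. This proves \eqref{eq:straight}.

\smallskip Let $y''$ be the other one of the points $0$ and $y$. By \eqref{eq:straight} and \eqref{eq:dyadic},
\begin{align*}
e^{\sigma(\ell_{0,n}(y'',z)-\ell_{0,n}(y',z))}=\mu\Big[e^{\sigma(\ell_{0,t_i}(y'',X_i)-\ell_{0,t_i}(y',X_i))}\Big]\geq\tfrac12e^{-C\sigma t_i}.
\end{align*}
Since $t_i\leq t_{j_0}+2|y|$, the two choices of $y'$ give \eqref{eq:env_up} and \eqref{eq:env_low}.\qed

\section{Proof of Theorem~\ref{thm:bottleneck}: Loss of memory}\label{sec:bottleneck}

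\subsection{Disjoint polymers}

Let $f,f'\colon(\R^d)^n\to[0,\infty)$ be deterministic measurable functions. Consider the random measures $f\prod_kM_k(\dd z_k)$ and $f'\prod_kM_k(\dd z_k)$ on paths, and assume that their total masses $Z$ and $Z'$ lie in $(0,\infty)$ almost surely. We call two paths \emph{disjoint} if $z_k\neq z_k'$ for all $k$. Let $q$ be the probability, given the environment, that independent samples from the two normalized measures are disjoint.

\begin{lemma}\label{lem:BK}
For all $h>0$ and $N\geq100$,
\begin{align*}
\P\big(Z\geq h,\ Z'\geq h,\ q\geq N^{-1}\big)\leq4\big(\P(Z\geq hN^{-2})+N^{-1}\big)\big(\P(Z'\geq hN^{-2})+N^{-1}\big).
\end{align*}
\end{lemma}

\begin{proof}
After multiplying $f$ and $f'$ by $N/h$, we may assume that $h=N$. Given the environment, let $\mathcal P$ and $\mathcal P'$ be independent Poisson processes of paths whose intensities are the two measures. Let $\mathcal D$ be the event that some path of $\mathcal P$ is disjoint from some path of $\mathcal P'$. We claim that
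\begin{align}\label{eq:BK}
\P(\mathcal D)\leq\E[1-e^{-Z}]\,\E[1-e^{-Z'}].
\end{align}

By monotone convergence it suffices to prove \eqref{eq:BK} when $f$ and $f'$ are bounded and have bounded support. The relevant sources $a=(k,z,\omega)$ then form a Poisson process with a finite intensity measure $\mathfrak m$. For $\theta\in[0,1]$, let $\Gamma_0$, $\Gamma_1$ and $\Gamma_2$ be independent Poisson processes of sources with intensities $(1-\theta)\mathfrak m$, $\theta\mathfrak m$ and $\theta\mathfrak m$. Build $\mathcal P$ from the environment $\Gamma_0+\Gamma_1$ and $\mathcal P'$ from $\Gamma_0+\Gamma_2$, and write $\P_\theta$ for the resulting law.

Adding a source $a$ to an environment adds to the process of paths an independent Poisson process, all of whose paths visit $a$. Let $\mathcal D_1^a$, $\mathcal D_2^a$ and $\mathcal D_0^a$ be the events that a disjoint pair exists after these paths have been added to $\mathcal P$, to $\mathcal P'$, and to both. The Margulis--Russo formula for Poisson processes \cite[Chapter 19]{LP17} states that the derivative of the mean of a bounded functional with respect to the intensity is the mean effect of adding one point. Here it reads
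\begin{align*}
\frac{\dd}{\dd\theta}\P_\theta(\mathcal D)=\int\Big(\P_\theta(\mathcal D_1^a\setminus\mathcal D)+\P_\theta(\mathcal D_2^a\setminus\mathcal D)-\P_\theta(\mathcal D_0^a\setminus\mathcal D)\Big)\mathfrak m(\dd a).
\end{align*}
Two disjoint paths cannot both visit $a$, so $\mathcal D_0^a=\mathcal D_1^a\cup\mathcal D_2^a$ and the integrand is non-negative. At $\theta=1$ the processes $\mathcal P$ and $\mathcal P'$ are independent, and $\mathcal D$ requires both to be non-empty. This proves \eqref{eq:BK}.

Suppose now that $Z,Z'\geq N$ and $q\geq1/N$. By Chebyshev's inequality, each process has at least $N/2$ paths with conditional probability at least $1-4/N$. In that case we can form $\lceil N/2\rceil$ independent pairs. Hence $\mathcal D$ has conditional probability at least $(1-4/N)^2(1-e^{-1/2})\geq\frac14$. The lemma follows from \eqref{eq:BK} and $\E[1-e^{-Z}]\leq\P(Z\geq1/N)+1/N$.
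\end{proof}

\subsection{Upper tails}

\begin{lemma}\label{lem:gain}
Assume \eqref{eq:P}. There exists $c_1\in(0,1)$ such that infinitely many regular frames contain a time $t\in(0,1]$ with $\P(H_t\geq c_1)\geq c_1$.
\end{lemma}

\begin{proof}
Suppose not. Then, as $T\to\infty$ along regular frames,
\begin{align}\label{eq:nogain}
\sup_{t\leq1}\P(H_t\geq\eps)\to0\qquad\text{for every }\eps>0.
\end{align}

\emph{Step 1: losses occur.} In a regular frame, $\E[\ell_{0,1}(0,0)^-]=1-1/\sigma\geq\frac12$ for large $T$. By Lemma~\ref{lem:moments} and the Paley--Zygmund inequality, there is $c>0$ with $\P(\ell_{0,1}(0,0)\leq-\frac14)\geq2c$. For $\theta\in(0,\frac14)$, let $\tau=1-2\theta$ and
\begin{align*}
\Xi\coloneqq\sup_{|x|,|y|\leq\theta}\ell_{0,\tau}(x,y).
\end{align*}
If $(x^*,y^*)$ is the maximizer, then
\begin{align*}
\ell_{-\theta,\tau+\theta}(0,0)\geq\Xi-D_{-\theta,0}(0,x^*)^--D_{\tau,\tau+\theta}(y^*,0)^--\theta.
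\end{align*}
By \eqref{eq:connect} and Markov's inequality, $2c\leq\P(\Xi<-\frac18)+8(2\theta^\kappa+\theta)$. We fix $\theta$ so small that
\begin{align}\label{eq:loss}
\P\big(\Xi\geq-\tfrac18\big)\leq1-c.
\end{align}

\emph{Step 2: gains do not occur.} We claim that for all fixed $R,\eps>0$,
\begin{align}\label{eq:nogain2}
\P\Big(\sup_{|x|_\infty,|y|_\infty\leq R}D_{0,\tau}(x,y)>\eps\Big)\to0.
\end{align}
By shear invariance and a finite covering, it suffices to treat the set $\{|x|,|y|\leq\eta\}$ for one small $\eta=\eta(\eps)\leq\theta$. On this set $D_{0,\tau}\leq\ell_{0,\tau}+\eps/2$. If $(x^*,y^*)$ maximizes $\ell_{0,\tau}$ there, then by \eqref{eq:connect} we have $\ell_{-\eta,0}(0,x^*)\geq-\eps/4$ with conditional probability at least $\frac12$. Hence
\begin{align*}
\P\big(\ell_{0,\tau}(x^*,y^*)\geq\eps/2\big)\leq2\P(H_{\tau+\eta}\geq\eps/4),
\end{align*}
which tends to zero by \eqref{eq:nogain}.

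\smallskip\emph{Step 3: a long polymer.} Let $K$ be a large integer, which is kept fixed as $T\to\infty$. By \eqref{eq:connect}, \eqref{eq:max} and \eqref{eq:tilt}, the following hold with probability at least $\frac34$, for all $0<t<K\tau$ and all $y$:
\begin{align*}
\ell_{0,K\tau}(0,0)\geq-10K^{1-\kappa},\qquad\ell_{0,t}(0,y)\leq CK-2|y|_\infty,\qquad\ell_{t,K\tau}(y,0)\leq CK.
\end{align*}
Write $e^{\sigma\ell_{0,K\tau}(0,0)}$ as an integral over the positions $wx_k$ at the rescaled times $k\tau$. Let $R=C'K$ with $C'$ large. By \eqref{eq:laplace}, the region where $|x_k|_\infty>R$ for some $k$ carries less than half of the integral. The rest has volume at most $(2Rw)^{dK}=e^{o(\sigma)}$. So there are points $x_0=0,x_1,\dots,x_K=0$ with $|x_k|_\infty\leq R$ such that
\begin{align*}
\sum_{k=1}^K\ell_k\geq-11K^{1-\kappa},\qquad\text{where }\ell_k\coloneqq\ell_{(k-1)\tau,k\tau}(x_{k-1},x_k).
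\end{align*}
We now apply \eqref{eq:nogain2} with $\eps=1/K$ in each of the $K$ blocks. With probability at least $\frac12$, we obtain in addition that
\begin{align*}
K^{-1}-\ell_k\geq\tfrac12|x_k-x_{k-1}|^2\quad\text{for all }k,\qquad\text{and}\qquad\sum_{k=1}^K(K^{-1}-\ell_k)\leq12K^{1-\kappa}.
\end{align*}

Let $m=\lfloor K^{\kappa/3}\rfloor$. The summands are non-negative, so there are $m$ consecutive blocks over which they add up to at most $24mK^{-\kappa}$. If $K$ is large, each of these blocks has $\ell_k\geq-\frac18$. By the Cauchy--Schwarz inequality, the sum of $|x_k-x_{k-1}|$ over them is at most $7mK^{-\kappa/2}\leq\theta/2$.

The endpoints of these $m$ blocks thus lie within distance $\theta$ of a single point of a $\frac\theta2$-net of $[-R,R]^d$. For a given net point and a given first block, this forces $m$ independent copies of the event in \eqref{eq:loss} to occur. A union bound gives
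\begin{align*}
\tfrac12\leq K(CK/\theta)^d(1-c)^m,
\end{align*}
which is false for large $K$.
\end{proof}

Next we choose the level at which Lemma~\ref{lem:BK} will be applied. Let $\vartheta\coloneqq e^{-\kappa/10}$.

\begin{lemma}\label{lem:level}
Assume \eqref{eq:P}, and let $\eps\in(0,1)$ and $U_0\geq1$. There exist $c_2>0$ and a sequence of frames with $T\to\infty$, each with a time $\tau\in(0,1]$ and a level $u\geq U_0$, such that $\pi(h)\coloneqq\P(H_\tau\geq h)$ satisfies
\begin{align}\label{eq:level}
\pi(u)\geq c_2,\qquad\pi(\vartheta u)\leq\pi(u)^{2/3},\qquad\pi(\eps^2u^2/2)\leq\frac{\pi(u)}{16d}.
\end{align}
\end{lemma}

\begin{proof}
Take a frame $(T,\sigma)$ and a time $t$ from Lemma~\ref{lem:gain}, and a large integer $j$ that does not depend on the frame. By \eqref{eq:restart}, $\P(H_{jt}\geq jc_1)\geq c_1^j$. We pass to the frame $(jT,j^{1-\kappa}\sigma)$ and set $\tau=t$, $U=c_1j^\kappa$ and $I=-\log\pi$. Using also \eqref{eq:max}, we get
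\begin{align}\label{eq:I}
I(U)\leq CU^{1/\kappa},\qquad I(h)\geq\log h\quad\text{for all }h>0.
\end{align}

Let $k=\lfloor5\kappa^{-1}\log U\rfloor$, so that $\vartheta^kU\geq U^{1/2}$. If $I(\vartheta u)<\frac23I(u)$ for $u=U,\vartheta U,\dots,\vartheta^{k-1}U$, then $I(U)\geq(3/2)^k\geq\frac23U^{2/\kappa}$. This contradicts \eqref{eq:I} when $j$ is large. So some $u_0\in[U^{1/2},U]$ satisfies the second condition in \eqref{eq:level}.

Define $u_{i+1}=\eps^2u_i^2/2$. For large $j$ we have $u_0\geq U_0$, $\vartheta u_{i+1}\geq u_i^{3/2}$ and $I(u_i)\geq2\log(16d)$ for all $i$. If the third condition in \eqref{eq:level} fails at $u_i$, then
\begin{align*}
I(u_{i+1})\leq I(u_i)+\log(16d)\leq\tfrac32I(u_i)\leq\tfrac32I(\vartheta u_{i+1}),
\end{align*}
so the second condition holds at $u_{i+1}$. If the third condition fails at all of $u_0,\dots,u_{i-1}$, then by \eqref{eq:I},
\begin{align*}
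(3/2)^i\log u_0\leq I(u_i)\leq CU^{1/\kappa}+i\log(16d).
\end{align*}
This bounds $i$, and hence $I(u_i)$, in terms of $U$ alone. We let $u$ be the first $u_i$ at which the third condition holds.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:bottleneck}}

We work with the frames of Lemma~\ref{lem:level}, where $\eps$ and $U_0$ are chosen below. Let $\lambda=\eps u$ and $\Lambda'=\Lambda\sqrt d+1$. The choice will ensure that $\lambda\geq\Lambda'$. For $a\in\R^d$, let $H(a)$ and $H^v(a)$ be the variables $H_\tau$ and $H_\tau^v$ for the polymer started from the rescaled position $a$, that is,
\begin{align*}
H^v(a)=\sup_y\big\{\ell_{0,\tau}(a,y)+v\cdot(y-a)\big\}-\tfrac12|v|^2\tau.
\end{align*}

\emph{The two starting points are equivalent.} The sequence $h_k=H(kx/w)$ is stationary, and $\E|h_k|\leq2$ by Lemma~\ref{lem:max}. By Lemma~\ref{lem:basic}(ii), $h_k+k^2|x|^2/\sigma$ is convex in $k$. Therefore
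\begin{align*}
h_1-h_0\leq\frac{h_k-h_0}k+\frac{k|x|^2}\sigma.
\end{align*}
Since $h_1-h_0$ is centered, $\E|h_1-h_0|\leq8/k+2k|x|^2/\sigma$ for all $k\geq1$. Hence $H(x/w)-H(0)\to0$ in probability.

\smallskip\emph{A favorable corridor.} From now on, $a$ ranges over $\{0,x/w\}$, and $T$ is so large that $|a|\leq1$. Let
\begin{align*}
E\coloneqq\Big\{H(0)\geq u,\quad|H(x/w)-H(0)|\leq1,\quad\max_{a,\pm,i}H^{\pm\lambda e_i}(a)<\lambda^2/2\Big\}.
\end{align*}
By the third condition in \eqref{eq:level},
\begin{align}\label{eq:PE}
\P(E)\geq\pi(u)-4d\,\pi(\lambda^2/2)-o(1)\geq\tfrac34\pi(u)-o(1).
\end{align}

Let $Y^\psi(a)\coloneqq\sigma^{-1}\log Z^\psi(wa)$, and let $\bar\psi(y)\coloneqq\Lambda(1+|y|)$ be the largest element of $\Psi_\Lambda$. We claim that there is $C_2\geq1$, depending only on $d$ and $\Lambda$, such that for large $T$,
\begin{align}
&\P\big(Y^{\bar\psi}(a)\geq h\big)\leq2d\,\pi(h-C_2)&&\text{for all }h,\label{eq:tailY}\\
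&|Y^\psi(a)-H(0)|\leq C_2\lambda&&\text{on }E,\text{ for all }\psi\in\Psi_\Lambda.\label{eq:sandwich}
\end{align}
Indeed, \eqref{eq:laplace} gives
\begin{align}\label{eq:Ybar}
Y^\psi(a)\leq Y^{\bar\psi}(a)\leq\sup_y\big\{\ell_{0,\tau}(a,y)+\Lambda'|y-a|_\infty\big\}+2\Lambda+2.
\end{align}
Applying \eqref{eq:tilt} with $\Lambda'$ in place of $\lambda$ yields \eqref{eq:tailY}.

On $E$, \eqref{eq:tilt} gives $\ell_{0,\tau}(a,y)\leq\lambda^2-\lambda|y-a|_\infty$. Considering separately $|y-a|_\infty\leq\lambda$ and $|y-a|_\infty>\lambda$, and using $H(a)\geq0$, we see that the supremum in \eqref{eq:Ybar} is at most $H(a)+\Lambda'\lambda$. This is the upper bound in \eqref{eq:sandwich}.

The same inequality shows that the maximizer $y^*$ of $\ell_{0,\tau}(a,\cdot)$ satisfies $|y^*-a|_\infty\leq\lambda$. We restrict the integral defining $Z^\psi(wa)$ to the unit ball around $wy^*$ and use Lemma~\ref{lem:basic}(ii). This gives $Y^\psi(a)\geq H(a)-\Lambda(3+\sqrt d\lambda)-o(1)$, which is the lower bound in \eqref{eq:sandwich}.

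We now fix
\begin{align*}
\eps\coloneqq\frac{1-\vartheta}{12C_2},\qquad U_0\coloneqq\max\big\{\Lambda'/\eps,(64d^2)^3\big\}.
\end{align*}

\emph{The polymers meet.} Let $q(\psi,\psi')$ be the probability that the polymer from $0$ with terminal condition $\psi$ and an independent polymer from $x$ with terminal condition $\psi'$ are disjoint. Let $\bar q\coloneqq q(\bar\psi,\bar\psi)$ and $N\coloneqq e^{5C_2\lambda\sigma}$, and define
\begin{align*}
\mathcal E_x\coloneqq E\cap\{\bar q<1/N\}.
\end{align*}
We apply Lemma~\ref{lem:BK} with $h=e^{\sigma(u-C_2\lambda)}$. Since $u-11C_2\lambda-C_2\geq\vartheta u$, we get from \eqref{eq:sandwich}, \eqref{eq:tailY} and \eqref{eq:level} that
\begin{align*}
\P(E\setminus\mathcal E_x)\leq4\big(2d\,\pi(\vartheta u)+N^{-1}\big)^2\leq16d^2\pi(u)^{4/3}+o(1)\leq\tfrac14\pi(u)+o(1).
\end{align*}
The last step uses $\pi(u)\leq1/U_0$. Together with \eqref{eq:PE}, this gives $\liminf\P(\mathcal E_x)\geq c_0\coloneqq c_2/2$, and $c_0$ does not depend on $x$.

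\smallskip\emph{Conclusion.} The total weight of the disjoint pairs is increasing in the terminal conditions. Hence, on $\mathcal E_x$ and for all $\psi,\psi'\in\Psi_\Lambda$, \eqref{eq:sandwich} gives
\begin{align*}
q(\psi,\psi')\leq\bar q\,\frac{Z^{\bar\psi}(0)Z^{\bar\psi}(x)}{Z^\psi(0)Z^{\psi'}(x)}\leq N^{-1}e^{4C_2\lambda\sigma}\leq e^{-\sigma}.
\end{align*}
If two paths are not disjoint, we can exchange their parts after the first $k$ with $z_k=z_k'$. By \eqref{eq:Z}, this involution preserves the weight of the pair when the terminal conditions are exchanged as well. Therefore
\begin{align*}
\big(1-q(\psi,\psi')\big)Z^\psi(0)Z^{\psi'}(x)\leq Z^{\psi'}(0)Z^\psi(x).
\end{align*}
The same holds with $\psi$ and $\psi'$ interchanged, and \eqref{eq:cross} follows.\qed

\section{Proofs of Theorem~\ref{thm:main} and Proposition~\ref{prop:P}}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
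By shear invariance, the kernels
\begin{align*}
Z_{s,t}(x+sv,y+tv)\,e^{v\cdot(y-x)+|v|^2(t-s)/2}
\end{align*}
are the partition functions of an environment with the same law as the original one. This change of variables turns the assumptions in (i) and (ii) into the same assumptions with $v=0$, after multiplying $\varphi_n$ by a constant. We may therefore take $v=0$ for the construction of $B^v$ and for (i) and (ii).

\smallskip\emph{Compactness.} Call a function a \emph{limit profile} if it is the pointwise limit of $Z_{0,n}(\cdot,z)/Z_{0,n}(0,z)$ along a sequence of pairs $(n,z)$ with $n\to\infty$ and $z/n\to0$. Consider a frame and a time $\tau>0$. Let $\mathcal G$ be the event of Theorem~\ref{thm:envelope} for the environment after time $\tau T$.

On $\mathcal G$, along any such sequence, the functions $L_{\tau T,n}(\cdot,z)-L_{\tau T,n}(0,z)$ are eventually bounded on each ball. They become convex after adding $|\cdot|^2$. A subsequence therefore converges locally uniformly to $\sigma\psi(\cdot/w)$ for some $\psi\in\Psi_\Lambda$. By \eqref{eq:env_up}, Theorem~\ref{thmx:crude}(ii) and dominated convergence,
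\begin{align}\label{eq:profile}
\frac{Z_{0,n}(x,z)}{Z_{0,n}(0,z)}\to\frac{Z^\psi(x)}{Z^\psi(0)}\qquad\text{for all }x
\end{align}
along this subsequence. In Theorem~\ref{thm:envelope}, $\delta$ is arbitrary. So almost surely every sequence has a subsequence that converges to a limit profile, and all limit profiles are real analytic by Lemma~\ref{lem:basic}(ii).

\smallskip\emph{There is only one limit profile.} Let
\begin{align*}
O(x)\coloneqq\lim_{m\to\infty}\operatorname{diam}\big\{L_{0,n}(x,z)-L_{0,n}(0,z)\colon n\geq m,\ |z|\leq n/m\big\}.
\end{align*}
This is the diameter of the set of logarithms of limit profiles evaluated at $x$. It is jointly measurable in $x$ and the environment.

Take $\Lambda$ from Theorem~\ref{thm:envelope} with $\delta=\frac12$, and take the frames and times of Theorem~\ref{thm:bottleneck}. The events $\mathcal E_x$ and $\mathcal G$ are independent. On their intersection, $O(x)\leq2e^{-\sigma}$ by \eqref{eq:cross} and \eqref{eq:profile}. Letting $T\to\infty$, we obtain
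\begin{align*}
\P(O(x)=0)\geq c_0/2\qquad\text{for every }x\in\R^d.
\end{align*}
By Fubini's theorem, the set $\{x\colon O(x)=0\}$ has positive Lebesgue measure with positive probability. Real analytic functions that agree on a set of positive measure are equal, so $\P(O\equiv0)>0$. The event $\{O\equiv0\}$ is invariant under spatial translations, under which the environment is ergodic. Hence $O\equiv0$ almost surely.

\smallskip\emph{Part (i).} By stationarity in time, almost surely the ratio $Z_{t,n}(y,z)/Z_{t,n}(0,z)$ converges for all $t\in\Z$ and $y\in\R^d$, as $n\to\infty$ and $z/n\to0$. By Theorem~\ref{thm:envelope} it is eventually bounded by $e^{C(1+|y|)}$, with a random constant $C$. For $s<t$, dominated convergence shows that
\begin{align*}
\frac{Z_{s,n}(x,z)}{Z_{t,n}(0,z)}=\int Z_{s,t}(x,y)\frac{Z_{t,n}(y,z)}{Z_{t,n}(0,z)}\dd y
\end{align*}
has a limit in $(0,\infty)$. Taking $t>\max(s,0)$, we see that the limit $B_s^0(x)$ in (i) exists. The same identity shows that $B^0$ satisfies \eqref{eq:solution}. The convergence is locally uniform by the convexity in Lemma~\ref{lem:basic}(ii).

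To identify the slope, note that Theorem~\ref{thm:envelope} gives
\begin{align*}
\limsup_{|x|\to\infty}\frac{|\log B_0^0(x)|}{|x|}\leq\frac{\Lambda\sigma}w=\Lambda\sqrt{\sigma/T}
\end{align*}
with probability at least $1-\delta$. By Lemma~\ref{lem:regular}, there are frames with $T\to\infty$ and $\sigma/T\to0$. Thus $B_0^0$ has slope $0$ almost surely, and so does every $B_t^0$.

\smallskip\emph{Part (ii).} Fix $s$ and $x$. By Theorem~\ref{thmx:crude}(iii) and the assumption on $\varphi_n$,
\begin{align*}
L_{s,n}(x,y)+\log\varphi_n(y)=-\frac{|y-x|^2}{2(n-s)}+o(n+|y|)\qquad\text{uniformly in }y.
\end{align*}
For each $\eps>0$, the region $|y|>\eps n$ therefore carries a vanishing fraction of both integrals in (ii). Up to a factor that tends to one, their quotient is a weighted average of $Z_{s,n}(x,y)/Z_{0,n}(0,y)$ over $|y|\leq\eps n$. We let $n\to\infty$ and then $\eps\to0$, and apply (i). Local uniformity again follows from convexity.

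\smallskip\emph{Part (iii).} Let $v$ be arbitrary and $\varphi_n=u_n/u_n(0)$. These functions are continuous, have slope $v$ and all have the same law. Hence $\sup_y|\log\varphi_n(y)-v\cdot y|/(n+|y|)\to0$ in probability, and almost surely along a subsequence. By \eqref{eq:solution}, the quotient in (ii) equals $u_s(x)/u_0(0)$ for all large $n$. Applying (ii) along the subsequence gives $u_s(x)/u_0(0)=B_s^v(x)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:P}]
By assumption, there are arbitrarily large $u$ with $\nu((u,\infty))\geq u^{-b-1}$. Let $A_k$ be the event that $\Pi_k$ contains a source with $|z|\leq1$ and $\omega>u$. Its probability $\alpha$ is at least $cu^{-b-1}$, and on $A_k$ we have $L_{k-1,k}(0,0)\geq\beta u-C$.

Let $n=\lceil1/\alpha\rceil$ and $A_k'=\{L_{0,k-1}(0,0)\geq-4G(n)\}$, where $A_1'$ is the sure event. Then $A_k'$ is independent of $A_k$ and has probability at least $\frac34$. Let $S$ be the number of $k\leq n$ for which $A_k\cap A_k'$ occurs. We have $\E[S]\geq\frac34n\alpha$ and $\E[S^2]\leq n\alpha+(n\alpha)^2$, so $\P(S>0)\geq\frac9{32}$.

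On $\{S>0\}$, Lemma~\ref{lem:basic}(iii) gives $\max_{k\leq n}\mathsf H_k\geq\beta u-C-4G(n)$. Lemma~\ref{lem:max}, which does not use \eqref{eq:P}, then implies $\beta u-C-4G(n)\leq16G(n)$. Hence $G(n)\geq cu\geq c'n^{1/(b+1)}$ for arbitrarily large $u$, and \eqref{eq:P} follows.
\end{proof}

\appendix
\section{Proof of Theorem~\ref{thmx:crude}}

The argument combines a martingale estimate with a doubling inequality, as is customary for subadditive models; compare \cite{BCK14,BL19}. We use the following elementary bound. If $R\geq1$ satisfies $P(R>r)\leq Ce^{-r^2/(Cn)}$, then there is $C'$ such that, for all $S\geq1$ and $\theta\in(0,1]$,
\begin{align}\label{eq:gauss}
E\big[e^{SR^\theta};R>C'nS\big]\leq1,\qquad\text{and hence}\qquad\log E\big[e^{SR^\theta}\big]\leq1+S(C'nS)^\theta.
\end{align}
Let $r\coloneqq25d$, $W_{s,t}(x,y)\coloneqq Z_{s,t}(x,y)/p_{t-s}(y-x)$ and $m(n)\coloneqq\E[\log W_{0,n}(0,0)]$. By \eqref{eq:FK}, $W_{s,t}(x,y)\geq1$, and its law depends only on $t-s$.

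\smallskip\emph{Growth of the potential.} Let $\Omega'\coloneqq\sup_{(z,\omega)\in\Pi_k}\beta\omega^+(1+|z|)^{-1/20}$. Bounding the supremum of the $100d$-th powers by their sum and using \eqref{eq:M}, we get $\Omega'\in L^{4r}$. Every source satisfies
\begin{align*}
\beta\omega\leq\Omega'(1+|x|)^{1/20}+|z-x|^2+(1+\Omega')^2.
\end{align*}
Moreover $p_{1/4}(z-x)\leq e^{-2|z-x|^2}$ and $e^{-|z-x|^2}\leq C(1+|x|)^{d+1}(1+|z|)^{-d-1}$, and the sum of $(1+|z|)^{-d-1}$ over $\Pi_k$ is integrable. Therefore $V_k(x)\leq\Omega_k(1+|x|)^{1/20}$, with i.i.d.\ variables $\Omega_k\in L^{2r}$. Together with \eqref{eq:FK} and \eqref{eq:gauss}, this proves (ii).

\smallskip\emph{Concentration.} Let $W=W_{0,n}(0,0)$, and let $W^{(k)}\geq1$ be the same quantity with $V_k$ replaced by zero. Apply \eqref{eq:gauss} with $R=1+\max_j|X_j|$ and $S=1+\sum_{j\leq n}\Omega_j$. We obtain $W^{(k)}\leq W\leq W^{(k)}e^{\Omega_k(C'nS)^{1/20}}+1$. By H\"older's inequality, $\|\log W-\log W^{(k)}\|_r\leq Cn^{1/10}$. Since $W^{(k)}$ does not depend on $\Pi_k$, the martingale differences of $\log W$ obey the same bound. Burkholder's inequality gives
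\begin{align}\label{eq:conc}
\|\log W_{0,n}(0,0)-m(n)\|_r\leq Cn^{3/5}.
\end{align}

Let $\zeta_n(x,y)=\log W_{0,n}(x,y)-m(n)$. As in Lemma~\ref{lem:basic}(ii), $\zeta_n+|x|^2+|y|^2$ is convex. So $\zeta_n$ is at most a constant plus its average over a unit ball of $\R^{2d}$. Since $r/10>2d$, it follows from \eqref{eq:conc} that
\begin{align}\label{eq:Xi}
\Xi_n\coloneqq1+\sup_{x,y\in\R^d}\frac{\zeta_n(x,y)^+}{(1+|x|+|y|)^{1/10}}+\sup_{x,y\in\Z^d}\frac{\zeta_n(x,y)^-}{(1+|x|+|y|)^{1/10}}\quad\text{satisfies}\quad\|\Xi_n\|_r\leq Cn^{3/5}.
\end{align}

\emph{The mean.} We have $W_{0,n+k}(0,0)=E_{0,n+k}^{0,0}[W_{0,n}(0,X_n)W_{n,n+k}(X_n,0)]$. By Jensen's inequality, $m$ is superadditive. For $k=n$, \eqref{eq:gauss} with $\theta=\frac1{10}$ and \eqref{eq:Xi} give
\begin{align*}
m(2n)\leq2m(n)+Cn^{1/10}\E\big[\Xi_n^{11/10}\big]\leq2m(n)+Cn^{4/5}.
\end{align*}
Iterating, we find that $F=\lim m(n)/n$ is finite and that $0\leq nF-m(n)\leq Cn^{4/5}$. Together with \eqref{eq:conc}, this gives the bounds on $L_{0,n}(0,0)$ in (i). The remaining bound in (i) follows from
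\begin{align*}
\sup_yL_{0,n}(0,y)\leq\sup_y\Big\{\Xi_n(1+|y|)^{1/10}-\frac{|y|^2}{2n}\Big\}\leq Cn^{1/10}\Xi_n^{11/10}.
\end{align*}

\emph{Part (iii).} By \eqref{eq:Xi} and the Borel--Cantelli lemma, almost surely for large $n$, the versions of $\Xi$ for the time intervals $[s,n]$ and $[s+1,n-1]$ are at most $n^{4/5}$ for all $|s|\leq n/2$. This gives the upper bound on $\Delta_{s,n}$.

For the lower bound, let $x'$ and $y'$ be lattice points within distance $\sqrt d$ of the segment from $(s,x)$ to $(n,y)$, at times $s+1$ and $n-1$. By Lemma~\ref{lem:basic}(iii) and $W\geq1$, we have $\Delta_{s,n}(x,y)\geq\Delta_{s+1,n-1}(x',y')-C$. Altogether $|\Delta_{s,n}(x,y)|\leq Cn^{4/5}(1+|x|+|y|)^{1/10}$, which implies (iii).\qed

\begin{thebibliography}{99}

\bibitem{A23} K.~S. Alexander. Geodesics, bigeodesics, and coalescence in first passage percolation in general dimension. \emph{Electron. J. Probab.} 28, 2023.

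\bibitem{BCK14} Y.~Bakhtin, E.~Cator and K.~Khanin. Space-time stationary solutions for the Burgers equation. \emph{J. Amer. Math. Soc.} 27, 2014.

\bibitem{BK18} Y.~Bakhtin and K.~Khanin. On global solutions of the random Hamilton--Jacobi equations and the KPZ problem. \emph{Nonlinearity} 31, 2018.

\bibitem{BL19} Y.~Bakhtin and L.~Li. Thermodynamic limit for directed polymers and stationary solutions of the Burgers equation. \emph{Comm. Pure Appl. Math.} 72, 2019.

\bibitem{BHS22} R.~Basu, C.~Hoffman and A.~Sly. Nonexistence of bigeodesics in planar exponential last passage percolation. \emph{Comm. Math. Phys.} 389, 2022.

\bibitem{BSS23} R.~Basu, V.~Sidoravicius and A.~Sly. Rotationally invariant first passage percolation: concentration and scaling relations. arXiv:2312.14143.

\bibitem{BK85} J.~van den Berg and H.~Kesten. Inequalities with applications to percolation and reliability. \emph{J. Appl. Probab.} 22, 1985.

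\bibitem{BeL22} Q.~Berger and H.~Lacoin. The continuum directed polymer in L\'evy noise. \emph{J. \'Ec. polytech. Math.} 9, 2022.

\bibitem{BBP07} G.~Biroli, J.-P. Bouchaud and M.~Potters. Extreme value problems in random matrix theory and other disordered systems. \emph{J. Stat. Mech.}, 2007.

\bibitem{CY06} F.~Comets and N.~Yoshida. Directed polymers in random environment are diffusive at weak disorder. \emph{Ann. Probab.} 34, 2006.

\bibitem{D20} A.~Dunlap. Existence of stationary stochastic Burgers evolutions on $\R^2$ and $\R^3$. \emph{Nonlinearity} 33, 2020.

\bibitem{DGR21} A.~Dunlap, C.~Graham and L.~Ryzhik. Stationary solutions to the stochastic Burgers equation on the line. \emph{Comm. Math. Phys.} 382, 2021.

\bibitem{EKMS00} W.~E, K.~Khanin, A.~Mazel and Ya.~Sinai. Invariant measures for Burgers equation with stochastic forcing. \emph{Ann. of Math.} 151, 2000.

\bibitem{GHZ25} S.~Ganguly, M.~Hegde and L.~Zhang. van den Berg--Kesten-type correlation inequalities for disjoint polymers in the KPZ universality class. arXiv:2512.17823.

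\bibitem{GIKP05} D.~Gomes, R.~Iturriaga, K.~Khanin and P.~Padilla. Viscosity limit of stationary distributions for the random forced Burgers equation. \emph{Mosc. Math. J.} 5, 2005.

\bibitem{GJR23} S.~Groathouse, C.~Janjigian and F.~Rassoul-Agha. Existence of generalized Busemann functions and Gibbs measures for random walks in random potentials. Preprint, 2023.

\bibitem{JR20} C.~Janjigian and F.~Rassoul-Agha. Busemann functions and Gibbs measures in directed polymer models on $\Z^2$. \emph{Ann. Probab.} 48, 2020.

\bibitem{JRS22} C.~Janjigian, F.~Rassoul-Agha and T.~Sepp\"al\"ainen. Ergodicity and synchronization of the Kardar--Parisi--Zhang equation. Preprint, 2022.

\bibitem{J22} S.~Junk. Fluctuations of partition functions of directed polymers in weak disorder beyond the $L^2$-phase. arXiv:2202.02907.

\bibitem{JL26} S.~Junk and H.~Lacoin. Local limit theorem for directed polymers in a random environment in the full weak disorder regime. arXiv:2611.02998.

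\bibitem{K97} Y.~Kifer. The Burgers equation with a random force and a general model for directed polymers in random environments. \emph{Probab. Theory Related Fields} 108, 1997.

\bibitem{LP17} G.~Last and M.~Penrose. \emph{Lectures on the Poisson Process}. Cambridge University Press, 2017.

\bibitem{LN96} C.~Licea and C.~M. Newman. Geodesics in two-dimensional first-passage percolation. \emph{Ann. Probab.} 24, 1996.

\bibitem{N95} C.~M. Newman. A surface view of first-passage percolation. In \emph{Proceedings of the International Congress of Mathematicians (Z\"urich, 1994)}. Birkh\"auser, 1995.

\bibitem{S91} Ya.~G. Sinai. Two results concerning asymptotic behavior of solutions of the Burgers equation with force. \emph{J. Stat. Phys.} 64, 1991.

\end{thebibliography}

\end{document}
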